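\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[H\"ormander operators with hyperbolic phases]{H\"ormander-type operators with hyperbolic phases in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

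\begin{abstract}
For H\"ormander-type oscillatory integral operators in $\R^3$ of indefinite signature, Stein's range $p\ge4$ cannot be improved in general. We show that it improves to $p\ge 10/3$ as soon as no line has contact of order greater than three with the surfaces attached to the phase. This condition holds for an open and dense set of phases, and $10/3$ is the best exponent valid under it. If the order of contact is at most $k$, we obtain the range $p\ge 4-2/k$. The proof carries the decomposition into null strips of Buschenhenke, M\"uller and Vargas over to variable coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $a\in C_c^\infty(\R^n\times\R^{n-1})$, let $\phi$ be real and smooth near $\supp a$, and put
$$
T_\la f(x):=\int e^{i\la\phi(x;\xi)}a(x;\xi)f(\xi)\,d\xi,\qquad \la\ge1.
$$
One calls $\phi$ a \emph{H\"ormander phase} if $\pa_x\pa_\xi\phi$ has rank $n-1$ and the hypersurfaces $S_x$ parametrized by $\xi\mapsto\nabla_x\phi(x;\xi)$ have non-vanishing Gaussian curvature. H\"ormander's problem \cite{Ho} is to find the exponents $p$ for which
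\begin{equation}\label{main}
\|T_\la f\|_{L^p(\R^n)}\le C_\ve\,\la^{-n/p+\ve}\|f\|_{L^p(\R^{n-1})}\qquad\text{for all }\ve>0.
\end{equation}
Phases that are linear in $x$ correspond to the Fourier restriction problem.

The case $n=2$ was settled by Carleson and Sj\"olin \cite{CS} and H\"ormander \cite{Ho}. Stein \cite{St} proved \eqref{main} for $p\ge 2(n+1)/(n-1)$, which means $p\ge4$ in $\R^3$. Bourgain \cite{Bo} found a phase in $\R^3$ for which this is optimal. He also showed that for generic analytic phases an $L^\infty\to L^p$ estimate holds for some $p<4$, but not for all $p>3$. The best ranges valid for all phases of a given signature are now known in every dimension \cite{BG,GHI,HI}.

From now on let $n=3$. If the surfaces $S_x$ are positively curved, Lee \cite{Le} proved \eqref{main} for $p\ge10/3$. Bourgain and Guth \cite{BG}, building on Wisewell \cite{Wi}, showed that this is optimal. Better ranges for such phases under further hypotheses were obtained in \cite{GWZ,DGGZ}.

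Less is known for \emph{hyperbolic} phases, that is, when the $S_x$ are negatively curved. Bourgain's example is of this kind. For a single fixed surface, Buschenhenke, M\"uller and Vargas \cite{BMV} and Guo and Oh \cite{GO} proved restriction estimates for $p>13/4$, and the range $p>22/7$ was reached in \cite{DW,GLX}. For variable coefficients, estimates beyond the universal ones were given, under additional hypotheses, in \cite{Bo}, in \cite{CGGHIW} and in the recent preprint \cite{BHR}. We know of no earlier result that reaches $p=10/3$ for an open set of hyperbolic phases.

\smallskip
The purpose of this article is to show that the gap between $10/3$ and $4$ arises only when the surfaces $S_x$ are approximated unusually well by lines. Write $S_x$ near the point $\nabla_x\phi(x;\xi)$ as the graph of a function $q$, the point lying above $u\in\R^2$. The \emph{order of contact} $k(x;\xi)$ is the least $k\le\infty$ such that
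$$
\sum_{j=2}^k|\pa_\om^jq(u)|\ne0\qquad\text{for every unit vector }\om\in\R^2 .
$$
This is the highest order of contact between $S_x$ and a line through that point. It does not depend on the coordinates, and it is upper semicontinuous. For hyperbolic phases one always has $k(x;\xi)\ge3$. Our main result is

\begin{thm}\label{thm1}
Let $\phi$ be a hyperbolic H\"ormander phase in $\R^3$ with $k(x;\xi)=3$ on $\supp a$. Then \eqref{main} holds for all $p\ge10/3$.

This range is sharp. There is such a phase for which \eqref{main} fails for every $p<10/3$, even with $\|f\|_\infty$ on the right-hand side.
\end{thm}

The condition $k(0;0)=3$ says that the cubic Taylor term of $q$ vanishes on neither null line of the quadratic term. This is an open condition on the $4$-jet of $\phi$. Choose coordinates $x=(x',t)$ with $\pa_{x'}\pa_\xi\phi$ invertible. Adding $tP(\xi)$ to $\phi$, with $P$ a small cubic form, keeps the quadratic term and changes the cubic term at will. So the condition is also dense. Together with Lee's theorem for positive curvature, this gives

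\begin{cor}\label{cor}
There is an open and dense set of $4$-jets of H\"ormander phases at the origin of $\R^3\times\R^2$ with the following property. If $\phi$ has such a jet, of either signature, and $\supp a$ is close enough to the origin, then \eqref{main} holds for all $p\ge10/3$.
\end{cor}

Theorem \ref{thm1} is contained in the next two statements.

\begin{thm}\label{thm2}
Let $\phi$ be a hyperbolic H\"ormander phase in $\R^3$, and let $3\le k<\infty$. If $k(x;\xi)\le k$ on $\supp a$, then \eqref{main} holds for all $p\ge4-2/k$.
\end{thm}

\begin{prop}\label{sharp}
There are phases and amplitudes as in Theorem \ref{thm2}
\begin{enumerate}
\item with $k=3$, such that \eqref{main} fails for $p<10/3$, even for the norm $\|f\|_\infty$;
\item with any given $k\ge 3$, such that \eqref{main} fails for $p<4-\frac4{k+2}$.
\end{enumerate}
\end{prop}

\begin{remarks}
a) For $k\ge4$ a gap remains between Theorem \ref{thm2} and Proposition \ref{sharp}, although both exponents tend to $4$. For $k=3$ the exponent is sharp for the class of phases. Individual phases may satisfy better estimates.

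b) Theorem \ref{thm1} covers the H\"ormander phases that solve the eikonal equation $\pa_t\phi=|\nabla_{x'}\phi|_g^\alpha$ with $\nabla_{x'}\phi\ne0$, where $0<\alpha<1$ and $g$ is any Riemannian metric, possibly depending on $t$. The case $\alpha=1/2$ is that of deep water waves. Indeed, for $q(u)=|u|^\alpha$ and $u=(0,1)$, the unit null vectors satisfy $\om_2^2=1/(2-\alpha)$, and for these $\pa_\om^3q(u)=-2\alpha(1-\alpha)\om_2\ne0$.
\end{remarks}

\noindent\textsc{Outline of the paper:}
We start from the key idea of \cite{BMV}. The transversality needed for bilinear estimates on a hyperbolic surface splits into two factors. As a result it can fail only on a few thin rectangles along null directions. Each of these rectangles can be rescaled anisotropically, and the result lies in the original class of surfaces.

With variable coefficients the rectangles move with $x$. We show that a rectangle of area $\de$ can still be used on a whole cube of side length about $\de^{1-2/k}$. Passing to such cubes costs a factor $\de^{-(1-2/k)}$ in the integral of $|T_\la f|^p$, while rescaling the rectangle gains $\de^{p-3}$. The two factors balance at $p=4-2/k$.

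Section \ref{aux} collects auxiliary results. Section \ref{geo} treats a fixed surface and follows \cite{BMV}, with one addition: we need transversality at both caps of a pair. The same need is met in \cite{GLX} by a combinatorial selection. Sections \ref{charts} and \ref{broad} deal with the dependence on $x$. Freezing coefficients on small balls is an idea we take from \cite{BHS}. Section \ref{proof} contains the induction on scales, which uses the broad--narrow dichotomy of \cite{BG}. The examples are in Section \ref{examples}.

\medskip
\noindent\textsc{Convention:}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Constants may depend on $\phi$, $a$, $k$, $\ve$ and the integer $M$ below. They never depend on $\la$, and they depend on the parameters $\rho$ and $c$ only where a subscript says so. We put $\Sigma:=[-1,1]^2$ and $\D:=\{\eta\in\R^2:|\eta|\le10\}$.

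\section{Auxiliary results}\label{aux}

The first lemma is a version of the sublevel lemma and the derivative lemma of \cite[Corollary 2.2 and Lemma 2.4]{BMV}. We include a short proof of the form that we need.

\begin{lemma}\label{sublevel}
Let $m\ge1$, $C_0\ge1$ and $0<\rho<1$. The following hold with constants depending only on $m$ and $C_0$.
\begin{enumerate}
\item Let $\|g\|_{C^m([-5,5])}\le C_0$. Then $\{v\in[-3,3]:|g(v)|\le C_0\rho\}$ can be covered by $O(\rho^{-1/m})$ intervals $I\subset[-4,4]$ with $\rho\le|I|\le\rho^{1/m}$, on each of which $|g|\lesssim\rho$.
\item Let $0<\ell\le\rho^{1/m}$. Suppose that $|G(v)|\le C_0\rho$ for $|v|\le\ell/2$ and $|G^{(m)}(v)|\le C_0$ for $|v|\le C_0\ell$. Then $|G^{(j)}(v)|\lesssim\rho\,\ell^{-j}$ for $|v|\le C_0\ell$ and $0\le j\le m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Split $[-3,3]$ into $O(\rho^{-1/m})$ intervals of length at most $\rho^{1/m}$. On each of them, $g$ is within $C_0\rho$ of a Taylor polynomial $P$ of degree less than $m$. The set where $|P|\le2C_0\rho$ consists of at most $2m$ intervals. It contains the points where $|g|\le C_0\rho$, and $|g|\le3C_0\rho$ on it. Intervals shorter than $\rho$ may be extended to length $\rho$, because $|g'|\le C_0$.

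(2) Let $P$ be the Taylor polynomial of $G$ at $0$ of degree $m-1$. For $|v|\le C_0\ell$ we have $|(G-P)^{(j)}(v)|\lesssim\ell^{m-j}\le\rho\,\ell^{-j}$. In particular $|P|\lesssim\rho$ for $|v|\le\ell/2$. All norms on polynomials of degree less than $m$ are equivalent, so scaling gives $|P^{(j)}(v)|\lesssim\rho\,\ell^{-j}$ for $|v|\le C_0\ell$.
\end{proof}

For $M\ge3$ and $\theta>0$, let $\Hyp^M(\theta)$ be the class of smooth functions $\psi$ on $\D$ with $\psi(0)=0$, $\nabla\psi(0)=0$ and
$$
|\pa^\alpha(\psi(\eta)-\eta_1\eta_2)|\le\theta\qquad\text{for }\eta\in\D,\ 2\le|\alpha|\le M .
$$
As in \cite{BMV}, transversality is measured by
$$
\Gamma_\eta(\eta^1,\eta^2):=\big\langle (D^2\psi(\eta))^{-1}\big(\nabla\psi(\eta^2)-\nabla\psi(\eta^1)\big),\ \nabla\psi(\eta^2)-\nabla\psi(\eta^1)\big\rangle .
$$
We use the following case of Lee's bilinear theorem \cite[Theorem 1.1]{Le}.

\begin{thm}[Lee]\label{lee}
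For every $\gamma_0>0$ there is $\theta_0>0$ with the following property. Let $\psi\in\Hyp^3(10^{-3})$, and let $U_1,U_2\subset3\Sigma$ be squares such that
$$
|\Gamma_{\eta^i}(\eta^1,\eta^2)|\ge\gamma_0\qquad\text{for all }\eta^1\in U_1,\ \eta^2\in U_2,\ i=1,2 .
$$
Let $\Phi(w;\eta)=w'\cdot\eta+w_3\psi(\eta)+E(w;\eta)$ be smooth on $[-3,3]^3\times\D$, with $\|E\|_{C^3}\le\theta_0$. Let $b_i$ be smooth and supported in $[-2,2]^3\times U_i$. Then for $p\ge10/3$, $\mu\ge1$ and $\ve>0$,
$$
\int_{\R^3}\prod_{i=1}^2\Big|\int e^{i\mu\Phi(w;\eta)}b_i(w;\eta)g_i(\eta)\,d\eta\Big|^{p/2}dw\le C\mu^{-3+\ve}\|g_1\|_2^{p/2}\|g_2\|_2^{p/2}.
$$
Here $C$ depends only on $\gamma_0$, $p$, $\ve$ and on upper bounds for finitely many derivatives of $\psi$, $E$, $b_1$ and $b_2$.
\end{thm}

Lee's hypothesis is a lower bound for a continuous expression in the derivatives of $\Phi$ of order at most three. For $E=0$ this expression is $\Gamma_{\eta^i}(\eta^1,\eta^2)$, so the hypothesis persists for small $E$.

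We also use H\"ormander's $L^2$ theorem \cite{Ho}. If the mixed Hessian of a phase on $\R^2\times\R^2$ is invertible on the support of the amplitude, then the associated operator with parameter $\la$ has norm $O(\la^{-1})$ on $L^2(\R^2)$. The bound is uniform for phases depending smoothly on a parameter in a compact set.

\section{Strong separation and exceptional strips}\label{geo}

In this section $\psi\in\Hyp^M(10^{-3})$, and $\rho$ is the reciprocal of an integer that is large in terms of $M$. On $2\Sigma$ we have $|\nabla\psi|\le3$ and
\begin{equation}\label{bilip}
0.99\,|\eta-\eta'|\le|\nabla\psi(\eta)-\nabla\psi(\eta')|\le1.01\,|\eta-\eta'| .
\end{equation}

\subsection{Null vectors}
At each $\eta\in\D$ the Hessian $D^2\psi(\eta)$ has unit null vectors $e_1(\eta)$ and $e_2(\eta)$ close to the two coordinate axes. The quadratic form $\om\mapsto\pa_\om^2\psi(\eta)$ is the product of the linear forms $\om\wedge e_1(\eta)$ and $\om\wedge e_2(\eta)$ and a factor of size $\sim1$. Hence, for unit vectors $\om$,
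\begin{equation}\label{factor}
|\pa^2_\om\psi(\eta)|\sim\dist\big(\om,\{\pm e_1(\eta),\pm e_2(\eta)\}\big).
\end{equation}
If $\om$ is a unit vector orthogonal to $\nabla\psi(\eta^2)-\nabla\psi(\eta^1)$, then Cramer's rule gives
\begin{equation}\label{gamma}
\Gamma_\eta(\eta^1,\eta^2)=\frac{|\nabla\psi(\eta^2)-\nabla\psi(\eta^1)|^2}{\det D^2\psi(\eta)}\,\pa_\om^2\psi(\eta).
\end{equation}
Together these two formulas express the hyperbolic factorization of \cite[Section 3.1]{BMV}.

\subsection{Caps and exceptional families}
Partition $2\Sigma$ into $16\rho^{-12}$ squares $\tau$ of side length $\rho^6$, with centers $\eta_\tau$. We call them \emph{caps}.

\begin{defn}
Two caps $\tau,\tau'$ are \emph{strongly separated} if $|\eta_\tau-\eta_{\tau'}|\ge\rho$ and
$$
|\pa_\om^2\psi(\eta_\tau)|\ge\rho^3,\qquad|\pa_\om^2\psi(\eta_{\tau'})|\ge\rho^3,
$$
where $\om$ is a unit vector orthogonal to $\nabla\psi(\eta_\tau)-\nabla\psi(\eta_{\tau'})$.
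\end{defn}

The function $\Gamma$ is Lipschitz in all its arguments. So by \eqref{bilip} and \eqref{gamma}, strongly separated caps satisfy
\begin{equation}\label{sep}
|\Gamma_{\eta^i}(\eta^1,\eta^2)|\ge\rho^5/2\qquad\text{for }\eta^1\in2\tau,\ \eta^2\in2\tau',\ i=1,2 .
\end{equation}

Fix a maximal $\rho$-separated subset of the unit circle. For $\om$ in this set and $\beta\in\rho\Z$, define the \emph{exceptional family}
$$
Z(\om,\beta):=\{\tau:\ |\pa_\om\psi(\eta_\tau)-\beta|\le20\rho,\ \ |\pa_\om^2\psi(\eta_\tau)|\le20\rho\}.
$$
These families have two properties.
\begin{itemize}
\item[(P1)] Each cap belongs to at most $N_0$ exceptional families, where $N_0$ is an absolute constant.
\item[(P2)] For any unit vector $\om$ and any $\beta\in\R$, the caps with $|\pa_\om\psi(\eta_\tau)-\beta|\le5\rho$ and $|\pa_\om^2\psi(\eta_\tau)|\le5\rho$ all belong to one exceptional family.
\end{itemize}
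Property (P1) follows from \eqref{factor}, and (P2) follows by rounding $\om$ and $\beta$. Take $\om=e_1(\eta_\tau)$ and $\beta=\pa_\om\psi(\eta_\tau)$ in (P2). This shows that any two caps $\tau,\tau'$ with $|\eta_\tau-\eta_{\tau'}|\le\rho$ lie in a common exceptional family. In particular, every cap lies in one.

\subsection{The geometric lemma}

\begin{lemma}\label{geometric}
A set $\mathcal F$ of caps that contains no strongly separated pair is covered by at most $5N_0$ exceptional families.
\end{lemma}

\begin{proof}
Choose a maximal collection $\tau_1,\dots,\tau_n\in\mathcal F$ no two of which lie in a common exceptional family. Every cap of $\mathcal F$ shares a family with some $\tau_i$. By (P1) it suffices to show that $n\le5$.

Suppose that $n\ge6$. The centers $\eta^1,\dots,\eta^6$ of the first six caps have mutual distances greater than $\rho$. Let $\om_{ij}$ be a unit vector orthogonal to $\nabla\psi(\eta^i)-\nabla\psi(\eta^j)$. Call $i$ \emph{bad} for the pair $\{i,j\}$ if $|\pa^2_{\om_{ij}}\psi(\eta^i)|<\rho^3$. Each of the $15$ pairs has a bad index, so some index, say $1$, is bad for at least three pairs.

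By \eqref{factor}, two of these pairs, say $\{1,2\}$ and $\{1,3\}$, satisfy $\om_{1j}=\pm e+O(\rho^3)$ for the same null vector $e$ at $\eta^1$. Hence
\begin{equation}\label{online}
|\pa_e\psi(\eta^j)-\pa_e\psi(\eta^1)|\lesssim\rho^3,\qquad j=2,3 .
\end{equation}
Since $|\nabla\psi(\eta^2)-\nabla\psi(\eta^3)|\gtrsim\rho$, it follows that $\om_{23}=\pm e+O(\rho^2)$. One index, say $2$, is bad for the pair $\{2,3\}$. Therefore $|\pa_e^2\psi(\eta^2)|\lesssim\rho^2$. By \eqref{online} and (P2), the caps $\tau_1$ and $\tau_2$ lie in a common exceptional family. This is a contradiction.
\end{proof}

\subsection{Rescaling the exceptional families}
Given a function $q$, a point $u$, an invertible $2\times2$ matrix $L$ and $\de>0$, put
$$
q^{u,L,\de}(\eta):=\de^{-1}\big(q(u+L\eta)-q(u)-\nabla q(u)\cdot L\eta\big).
$$

\begin{lemma}\label{rescale}
The union of the caps of an exceptional family is covered by $O(\rho^{-1/(M-2)})$ parallelograms $\eta^0+L_1\Sigma$ with $\|L_1\|\le1$ and $\eta^0+L_1\D\subset\D$. For each of them there is $\de_1\in[\rho^3,\rho^{1/2}]$ such that $\psi^{\eta^0,L_1,\de_1}\in\Hyp^M(10^{-4})$.
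\end{lemma}

\begin{proof}
Let $Z^*\ne\emptyset$ be the union of the caps in $Z(\om,\beta)$. Write $\eta=r\om^\perp+v\om$, and regard $\psi$ as a function of $(r,v)\in[-5,5]^2$. On $Z^*$ we have
$$
|r|,|v|\le3,\qquad|\psi_v-\beta|\le30\rho,\qquad|\psi_{vv}|\le30\rho .
$$
The function $\psi_{vv}$ differs from the constant $2\om_1\om_2$ by at most $2\cdot10^{-3}$. So $\om$ is close to a coordinate axis, and $|\psi_{vv}|\le10^{-2}$ and $|\psi_{rv}|\ge0.9$ on the whole square.

\emph{Step 1: the covering.}
If $(r_*,v_*)\in Z^*$, then $|\psi_v(r_*,v)-\beta|\le0.1$ for all $|v|\le5$. Hence the equation $\psi_v(r,v)=\beta$ has exactly one solution $r=h(v)$ in $[-5,5]$, and $|h|\le4$. The derivatives of $h$ up to order $M-1$ are bounded. Thus $g(v):=\psi_{vv}(h(v),v)$ is bounded in $C^m$, where $m:=M-2$.

Points $(r,v)\in Z^*$ satisfy $|r-h(v)|\lesssim\rho$, and therefore $|g(v)|\lesssim\rho$. Cover these values of $v$ by the intervals of Lemma \ref{sublevel}(1). Fix one such interval $I$, put $\ell:=|I|$, and let $\eta^0$ be the point of the curve $r=h(v)$ over the midpoint of $I$.

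On $I$ we have $h'=-g/\psi_{rv}=O(\rho)$. Hence the part of $Z^*$ over $I$ lies within $O(\rho)$ of the segment $\{\eta^0+v\om:|v|\le\ell/2\}$, and
$$
G(v):=\pa_\om^2\psi(\eta^0+v\om)=O(\rho)\qquad\text{for }|v|\le\ell/2 .
$$
By \eqref{factor}, we can label the null vectors at $\eta^0$ and choose their signs so that $|e_2-\om|\lesssim\rho$ and $n_0:=\langle D^2\psi(\eta^0)e_1,e_2\rangle\in[1/2,2]$. Put
$$
L_1\zeta:=C_*(\rho\,\zeta_1e_1+\ell\,\zeta_2e_2),\qquad\de_1:=C_*^2\,n_0\,\rho\ell .
$$
For a large constant $C_*$, the parallelogram $\eta^0+L_1\Sigma$ contains the part of $Z^*$ over $I$. Since $\rho\le\ell\le\rho^{1/m}$, the conditions on $L_1$ and $\de_1$ hold for small $\rho$.

\emph{Step 2: the derivatives.}
The function $\psi_1:=\psi^{\eta^0,L_1,\de_1}$ has the same Hessian at $0$ as $\zeta_1\zeta_2$. It remains to show that its derivatives of order $3,\dots,M$ are $O(\ell)$ on $\D$. We have
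$$
|\pa_1^i\pa_2^j\psi_1(\zeta)|\lesssim\rho^{i-1}\ell^{j-1}\,|\pa_{e_1}^i\pa_{e_2}^j\psi(\eta)|,\qquad\eta=\eta^0+L_1\zeta .
$$
If $i\ge1$, this is $O(\ell^{i+j-2})=O(\ell)$.

If $i=0$, we need $|\pa_{e_2}^j\psi(\eta)|\lesssim\rho\,\ell^{2-j}$. For $j=M$ this holds because $\ell^m\le\rho$. For $3\le j<M$, write $\eta=\eta^0+v\om+O(\rho)$ with $|v|\lesssim\ell$. Then $\pa_{e_2}^j\psi(\eta)=G^{(j-2)}(v)+O(\rho)$, and Lemma \ref{sublevel}(2) gives the bound.
\end{proof}

\section{Charts for variable phases}\label{charts}

Let $\phi$ and $k$ be as in Theorem \ref{thm2}. Fix $M\ge k$, and put
$$
p:=4-\frac2k,\qquad\gamma:=1-\frac2k=p-3 .
$$

\subsection{Normalization}
After a partition of unity, translations and a rotation in $x=(x',t)$, we may assume that $a$ is supported near the origin and that $\pa_{x'}\pa_\xi\phi$ is invertible there. Choose a ball $X$ about $0$ and a disc $U$ about $\nabla_{x'}\phi(0;0)$ such that, for $y\in X$, the map $\xi\mapsto\nabla_{x'}\phi(y;\xi)$ has a smooth local inverse $\Xi_y$ on $U$. Then $S_y$ is locally the graph of
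$$
q_y(u):=\pa_t\phi(y;\Xi_y(u)).
$$
If $X$ and $U$ are small, then on $X\times U$ all derivatives of $q$ and $\Xi$ are bounded, and
\begin{equation}\label{type}
-\det D^2q_y(u)\sim1,\qquad\sum_{j=2}^k|\pa_\om^jq_y(u)|\gtrsim1\quad\text{for }|\om|=1 .
\end{equation}

\begin{defn}
A \emph{chart} at $y\in X$ is a triple $\fc=(u,L,\de)$ with $\|L\|\le1$, $u+L\D\subset U$ and $0<\de\le\de_0$, such that
$$
\psi_\fc:=q_y^{u,L,\de}\in\Hyp^M(10^{-3}).
$$
It is \emph{strict} if $\psi_\fc\in\Hyp^M(10^{-4})$. For $r>0$ we put $\Omega_r(\fc):=\Xi_y(u+rL\Sigma)$.
\end{defn}

Here $\de_0$ is a small constant depending on $\phi$ and $M$. The next lemma is the only place where the order of contact is used.

\begin{lemma}\label{size}
Every chart satisfies $|\det L|\sim\de$, $\|L\|^k\lesssim\de$, and
\begin{equation}\label{ecc}
\|L\|\,\|L^{-1}\|\sim\de^{-1}\|L\|^2\lesssim\de^{-\gamma}.
\end{equation}
Moreover, the functions $\psi_\fc$ form a bounded subset of $C^\infty(\D)$.
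\end{lemma}

\begin{proof}
We have $\det D^2\psi_\fc(0)=\de^{-2}(\det L)^2\det D^2q_y(u)$, so $|\det L|\sim\de$. Choose unit vectors $e,\om$ with $Le=\|L\|\om$. For $2\le j\le k$,
$$
\de^{-1}\|L\|^j\,|\pa_\om^jq_y(u)|=|\pa_e^j\psi_\fc(0)|\lesssim1 .
$$
By \eqref{type} and $\|L\|\le1$, this gives $\|L\|^k\lesssim\de$. Since $\|L^{-1}\|=\|L\|/|\det L|$, we obtain \eqref{ecc}. Finally, the derivatives of $\psi_\fc$ of order $j\ge k$ are $O_j(\de^{-1}\|L\|^j)=O_j(1)$.
\end{proof}

Below we discard all cubes that miss the $x$-projection of $\supp a$, and all frequency sets that miss its $\xi$-projection. We may take $\supp a$ as small as we like. The cubes will be small, and $\|L\|\lesssim\de_0^{1/k}$. So the objects that remain never leave $X\times U$.

\subsection{Moving the base point}
From now on $c>0$ is a small constant, to be chosen after $\rho$.

\begin{lemma}\label{move}
Let $\fc=(u,L,\de)$ be a strict chart at $y$, and let $|\tilde y-y|\le2c\de^\gamma$. Put $\tilde u:=\nabla_{x'}\phi(\tilde y;\Xi_y(u))$. Then $\tilde\fc:=(\tilde u,L,\de)$ is a chart at $\tilde y$, and $\Omega_1(\fc)$ lies in $\Omega_2(\tilde\fc)$ at distance $\gtrsim\de$ from its complement.
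\end{lemma}

\begin{proof}
Put $d:=|\tilde y-y|$, so that $|\tilde u-u|\lesssim d$. The derivatives of $\psi_{\tilde\fc}-\psi_\fc$ of order $2,\dots,M$ are $O(d\,\de^{-1}\|L\|^2)$. By \eqref{ecc} this is $O(c)$, so $\tilde\fc$ is a chart.

The map $H:=\nabla_{x'}\phi(\tilde y;\Xi_y(\cdot))$ differs from the identity by $O(d)$ in $C^1$. Hence, for $\eta\in\Sigma$,
$$
L^{-1}\big(H(u+L\eta)-\tilde u\big)=\eta+O(d\,\|L\|\,\|L^{-1}\|)=\eta+O(c).
$$
Thus $\Omega_1(\fc)\subset\Omega_{3/2}(\tilde\fc)$. The distance from this set to the complement of $\Omega_2(\tilde\fc)$ is $\gtrsim\|L^{-1}\|^{-1}\gtrsim\de$.
\end{proof}

\subsection{Passing to smaller cubes}
A wave packet meets only about $s/s'$ of the subcubes of side length $s'$ in a cube of side length $s$. The next lemma records this fact in $L^p$.

\begin{lemma}\label{localize}
Let $\fc=(u,L,\de)$ be a strict chart at the center $y$ of a cube $Q$ of side length $s\le c\de^\gamma$. Let $s'\le s$ satisfy $\la s'\de\ge\la^{\ve/2}$, and let $f$ be supported in $\Omega_1(\fc)$. Then there are cubes $Q_\nu$ of side length $s'$ covering $Q$, charts $\fc_\nu=(u_\nu,L,\de)$ at their centers $y_\nu$, and functions $f_\nu$ supported in $\Omega_2(\fc_\nu)$, such that
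\begin{gather}
s'\sum_\nu\|f_\nu\|_p^p\lesssim s\,\|f\|_p^p,\label{loc1}\\
|T_\la f-T_\la f_\nu|\lesssim\la^{-10}\|f\|_p\quad\text{on }Q_\nu .\label{loc2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\R^2)$ be even, with $0\le\chi\le1$ and $\chi=1$ on the unit disc. Let $P$ be the Fourier multiplier operator with symbol $\chi(\zeta/(C_1\la s'))$, where $C_1$ is large in terms of $\phi$. We claim that
\begin{equation}\label{avg}
\int_{|x-y|\le2s}\big\|P\big(e^{i\la\phi(x;\cdot)}f\big)\big\|_r^r\,dx\lesssim s\,s'^2\,\|f\|_r^r,\qquad2\le r<\infty .
\end{equation}
Let first $r=2$. For fixed $t$ and $\zeta$, H\"ormander's theorem gives
$$
\int_{|x'-y'|\le2s}\Big|\int e^{i\la\phi(x',t;\xi)}e^{-i\zeta\cdot\xi}f(\xi)\,d\xi\Big|^2dx'\lesssim\la^{-2}\|f\|_2^2 .
$$
Integrate this over $|\zeta|\lesssim\la s'$ and over an interval of length $4s$ in $t$. By Plancherel's theorem we get \eqref{avg} for $r=2$. The operators $P$ are uniformly bounded on $L^\infty$, so interpolation proves the claim.

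Now average over the translates of the lattice $s'\Z^3$. By \eqref{avg}, there is a translate whose points $y_\nu$ with $|y_\nu-y|\le2s$ satisfy
$$
\sum_\nu\|F_\nu\|_p^p\lesssim\frac s{s'}\|f\|_p^p,\qquad F_\nu:=e^{-i\la\phi(y_\nu;\cdot)}P\big(e^{i\la\phi(y_\nu;\cdot)}f\big).
$$
The cubes $Q_\nu$ centered at these points cover $Q$. Let $\fc_\nu$ be the chart at $y_\nu$ given by Lemma \ref{move}, and let $f_\nu$ be the restriction of $F_\nu$ to $\Omega_2(\fc_\nu)$. Then \eqref{loc1} holds.

For $x\in Q_\nu$ put $m_x(\xi):=a(x;\xi)e^{i\la(\phi(x;\xi)-\phi(y_\nu;\xi))}$. Then
$$
T_\la f(x)-T_\la F_\nu(x)=\int e^{i\la\phi(y_\nu;\xi)}f(\xi)\,(m_x-Pm_x)(\xi)\,d\xi .
$$
All $\xi$-derivatives of the phase of $m_x$ are $O(\la s')$. Integration by parts gives $|\widehat{m_x}(\zeta)|\lesssim_N|\zeta|^{-N}$ for $|\zeta|\ge C_1\la s'$. Hence $\|m_x-Pm_x\|_\infty\lesssim_N(\la s')^{2-N}$.

By Lemma \ref{move} and the decay of the kernel of $P$, we also have $|F_\nu-f_\nu|\lesssim_N\la^2(\la s'\de)^{-N}\|f\|_1$. Since $\la s'\ge\la s'\de\ge\la^{\ve/2}$, a large $N$ gives \eqref{loc2}.
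\end{proof}

\section{Estimates for the broad part}\label{broad}

Let $\fc=(u,L,\de)$ be a chart at $y$, and let $f$ be supported in $\Omega_2(\fc)$. We apply the notions of Section \ref{geo} to $\psi:=\psi_\fc$. For a cap $\tau$, let $f_\tau$ be the restriction of $f$ to $\Xi_y(u+L\tau)$.

\begin{prop}\label{broadprop}
Let $c$ be small enough in terms of $\rho$. Let $Q$ be a cube with center $y$ and side length $s\le c\de^\gamma$, and assume that $\mu:=\la s\de\ge1$. Then
\begin{equation}\label{trivial}
\int_Q|T_\la f|^p\lesssim\mu^3\la^{-3}\de^\gamma\|f\|_p^p .
\end{equation}
If $\tau_1$ and $\tau_2$ are strongly separated, then
\begin{equation}\label{bilinear}
\int_Q|T_\la f_{\tau_1}\,T_\la f_{\tau_2}|^{p/2}\lesssim_\rho\la^{-3+\ve}\de^\gamma\|f\|_p^p .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: straightening.}
Put
$$
R(x;v):=\phi(x;\Xi_y(u+v))-\phi(y;\Xi_y(u+v)).
$$
Then $R(y;v)=0$ and $\nabla_xR(y;v)=(u+v,\,q_y(u+v))$. Introduce the coordinates $z':=\nabla_vR(x;0)$ and $z_3:=t-y_3$. At $x=y$ we have $z=0$ and $\pa z'/\pa x'=I$. So $x\mapsto z$ is a diffeomorphism near $y$, with uniform bounds. Define $E_0$ by
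$$
R(x;v)=R(x;0)+z'\cdot v+z_3\big(q_y(u+v)-q_y(u)-\nabla q_y(u)\cdot v\big)+E_0(z;v).
$$
The function $E_0$ vanishes to second order on $\{v=0\}$, by the choice of $z'$. It vanishes to second order on $\{z=0\}$, by the formula for $\nabla_xR(y;v)$. Therefore
\begin{equation}\label{E0}
|\pa_z^\alpha\pa_v^\beta E_0(z;v)|\lesssim_{\alpha,\beta}|z|^{(2-|\alpha|)_+}|v|^{(2-|\beta|)_+}.
\end{equation}

\emph{Step 2: rescaling.}
Substitute $v=L\eta$, $z'=s\de\,({}^tL)^{-1}w'$ and $z_3=sw_3$. Then
$$
\la\big(R(x;v)-R(x;0)\big)=\mu\Phi(w;\eta),\qquad\Phi(w;\eta)=w'\cdot\eta+w_3\psi(\eta)+E(w;\eta),
$$
where $E:=(s\de)^{-1}E_0$. By Lemma \ref{size} we have $\de\|L^{-1}\|\lesssim1$, so the map $w\mapsto z$ has norm $O(s)$. From \eqref{E0} and \eqref{ecc} we obtain
\begin{equation}\label{E}
|\pa_w^\alpha\pa_\eta^\beta E(w;\eta)|\lesssim_{\alpha,\beta}(s\de)^{-1}s^2\|L\|^2\lesssim c
\end{equation}
for all $\alpha,\beta$, whenever $|z|\lesssim s$ and $\eta\in\D$. The image $W$ of $Q$ in the $w$-coordinates lies in $\{|w_3|\le1\}$. It may be very long in the $w'$-directions, but \eqref{E} holds on any fixed neighborhood of $W$.

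Put $g(\eta):=(e^{i\la\phi(y;\cdot)}f)(\Xi_y(u+L\eta))$ for $\eta\in2\Sigma$, and $g:=0$ elsewhere. Then
$$
|T_\la f(x)|=|\det L|\,|\tilde Tg(w)|,\qquad\tilde Tg(w):=\int e^{i\mu\Phi(w;\eta)}b(w;\eta)g(\eta)\,d\eta .
$$
The amplitude $b$ is the product of $a$, the Jacobian of $\Xi_y$, and a cutoff in $\eta$ that equals $1$ on $2\Sigma$ and is supported in $3\Sigma$. Its derivatives are uniformly bounded.

In the same way, $f_{\tau_i}$ corresponds to $g^i:=g\,1_{\tau_i}$. Here we use a cutoff that equals $1$ on $\tau_i$ and is supported in $2\tau_i$, and we call the resulting operator $\tilde T_i$.

We have $dx\sim s^3\de\,dw$ and $\|g\|_2^p\lesssim\|g\|_p^p\sim\de^{-1}\|f\|_p^p$. Moreover $s^3\de^p=\mu^3\la^{-3}\de^\gamma$ and $\mu\le\la$. So it suffices to prove
\begin{equation}\label{goal}
\int_W|\tilde Tg|^p\lesssim\|g\|_2^p,\qquad\int_W|\tilde T_1g^1\,\tilde T_2g^2|^{p/2}\lesssim_\rho\mu^{-3+\ve}\|g\|_2^p .
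\end{equation}

\emph{Step 3: unit boxes.}
Cover $W$ by those boxes $B_n:=(n+[0,1]^2)\times[-1,1]$, $n\in\Z^2$, that meet it. Let $\widehat{g_n}$ be the restriction of $\hat g$ to $\{|\zeta+\mu n|\le C_2\mu\}$, where $C_2$ is a large constant. Then $\sum_n\|g_n\|_2^2\lesssim\|g\|_2^2$.

For $w\in B_n$ we have $\nabla_\eta\Phi=n+O(1)$, and the higher $\eta$-derivatives of $\Phi$ are bounded. Integration by parts gives
$$
E_n:=\sup_{B_n}|\tilde T(g-g_n)|\lesssim\int_{|\zeta+\mu n|\ge C_2\mu}|\hat g(\zeta)|\,|\zeta+\mu n|^{-5}\,d\zeta .
$$
By the Cauchy--Schwarz inequality, $\sum_nE_n^2\lesssim\mu^{-8}\|g\|_2^2$. Since $|\tilde Tg_n|\lesssim\|g_n\|_2$ and $p\ge2$, the first estimate in \eqref{goal} follows.

Define $g_n^i$ and $E_n^i$ in the same way for $\tilde T_i$ and $g^i$. They obey the same bounds, with constants depending on $\rho$. On $B_n$,
$$
|\tilde T_1g^1\,\tilde T_2g^2|\lesssim_\rho|\tilde T_1g^1_n\,\tilde T_2g^2_n|+E^1_n\|g^2_n\|_2+E^2_n\|g^1_n\|_2+E^1_nE^2_n .
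$$
The last three terms have sum $O_\rho(\mu^{-4}\|g\|_2^2)$ over $n$. So their contribution to \eqref{goal} is admissible.

To the first term we apply Theorem \ref{lee}. We translate $w'$ by $n$, which only modulates $g_n^i$, and insert a smooth cutoff in $w$. By \eqref{sep} we may take $\gamma_0=\rho^5/2$. By \eqref{E} we have $\|E\|_{C^3}\le\theta_0$ once $c$ is small in terms of $\rho$. By Lemma \ref{size} and \eqref{E}, all the data range over bounded subsets of $C^\infty$. As $p\ge10/3$, we get
$$
\int_{B_n}|\tilde T_1g^1_n\,\tilde T_2g^2_n|^{p/2}\lesssim_\rho\mu^{-3+\ve}\|g_n^1\|_2^{p/2}\|g_n^2\|_2^{p/2}.
$$
Summing over $n$ gives the second estimate in \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{proof}

The operators $T_\la$ are uniformly bounded on $L^\infty$. By interpolation it suffices to treat $p=4-2/k$.

Let $0<\ve<1/2$. We choose the parameters in the following order. First take $M\ge\max\{k,\,2+6/\ve\}$. Then take $\de_0$, $\rho$ and $c$, each small in terms of the preceding ones. Finally, we may assume that $\la$ is large in terms of all of them.

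\subsection{The quantity to be estimated}
Consider a cube $Q$ of side length $s$ and a strict chart $\fc=(u,L,\de)$ at its center. We call the pair $(Q,\fc)$ \emph{admissible} if
\begin{equation}\label{adm}
c(\rho^3\de)^\gamma\le s\le c\de^\gamma\qquad\text{and}\qquad\la s\de\ge1 .
\end{equation}
For $j\ge0$, let $\cN_j$ be the least constant such that
$$
\int_Q|T_\la f|^p\le\cN_j\,\la^{-3}s\,\|f\|_p^p
$$
for all admissible pairs with $\de\le\rho^{j/2}\de_0$ and all $f$ supported in $\Omega_1(\fc)$. If $\rho^{j/2}<\la^{-1}$, there are no such pairs, and $\cN_j=0$.

It is enough to bound $\cN_0$. To see this, fix $(y,u)$ and choose null vectors $e_1,e_2$ of $D^2q_y(u)$ of length $\sim1$ with $\langle D^2q_y(u)e_1,e_2\rangle=1$. Let $L$ have the columns $\de_0^{1/2}e_1$ and $\de_0^{1/2}e_2$. For small $\de_0$, the triple $(u,L,\de_0)$ is a strict chart at $y$. So $\supp a$ is covered by $O_c(1)$ sets $Q\times\Omega_1(\fc)$ coming from admissible pairs with $\de=\de_0$ and $s=c\de_0^\gamma$. Hence
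\begin{equation}\label{start}
\|T_\la f\|_p^p\lesssim_c\cN_0\,\la^{-3}\|f\|_p^p .
\end{equation}

\subsection{The induction on scales step}
We claim that
\begin{equation}\label{rec}
\cN_j\le C_{\rho,c}\,\la^{3\ve}+C\rho^{-3/(M-2)}\cN_{j+1},
\end{equation}
where $C$ does not depend on $\rho$ or $c$. Let $(Q,\fc)$ and $f$ be as in the definition of $\cN_j$.

\smallskip
\noindent\textbf{Case 1:} $\la s\de\le\la^\ve$. By \eqref{adm} we have $\de^\gamma\lesssim_{\rho,c}s$. So \eqref{trivial} gives the first term in \eqref{rec}.

\smallskip
\noindent\textbf{Case 2:} $\la s\de>\la^\ve$. Put $s':=c(\rho^3\de)^\gamma$, so that $\rho^3s\le s'\le s$. Then $\la s'\de\ge\la^{\ve/2}$, and Lemma \ref{localize} applies. By \eqref{loc2},
\begin{equation}\label{split}
\int_Q|T_\la f|^p\lesssim\sum_\nu\int_{Q_\nu}|T_\la f_\nu|^p+\la^{-3}s\,\|f\|_p^p .
\end{equation}

Fix $\nu$ and write $F:=f_\nu$. We use the caps and exceptional families of $\psi_{\fc_\nu}$. Let $\mathcal Z$ be the collection of all non-empty intersections of exceptional families. By (P1), each cap lies in at most $2^{N_0}$ members of $\mathcal Z$. For $\Delta\in\mathcal Z$ put $F_\Delta:=\sum_{\tau\in\Delta}F_\tau$. Then
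\begin{equation}\label{overlap}
\sum_{\Delta\in\mathcal Z}\|F_\Delta\|_p^p\le2^{N_0}\|F\|_p^p .
\end{equation}

Given $x\in Q_\nu$, call a cap $\tau$ \emph{large} if $|T_\la F_\tau(x)|\ge\rho^{12}|T_\la F(x)|/32$. If two large caps $\tau_1,\tau_2$ are strongly separated, then
$$
|T_\la F(x)|\le32\rho^{-12}\,|T_\la F_{\tau_1}(x)\,T_\la F_{\tau_2}(x)|^{1/2}.
$$
Otherwise, by Lemma \ref{geometric}, the large caps lie in a union of at most $5N_0$ exceptional families. The caps outside this union contribute at most $|T_\la F(x)|/2$. As in \cite{BMV}, we expand the sum over the union by inclusion and exclusion. This gives
$$
|T_\la F(x)|\le2^{5N_0+1}\max_{\Delta\in\mathcal Z}|T_\la F_\Delta(x)| .
$$
We raise both bounds to the power $p$ and integrate over $Q_\nu$. By \eqref{bilinear} and $\de^\gamma\lesssim_{\rho,c}s'$,
\begin{equation}\label{bn}
\int_{Q_\nu}|T_\la F|^p\le C_{\rho,c}\,\la^{-3+\ve}s'\,\|F\|_p^p+C\sum_{\Delta\in\mathcal Z}\int_{Q_\nu}|T_\la F_\Delta|^p .
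\end{equation}

Each $\Delta$ is contained in an exceptional family. By Lemma \ref{rescale}, $F_\Delta$ is therefore a sum of $O(\rho^{-1/(M-2)})$ functions with disjoint supports, each supported in a set $\Omega_1(\fc')$, where
$$
\fc'=(u_\nu+L\eta^0,\ LL_1,\ \de'),\qquad\de':=\de\de_1\in[\rho^3\de,\ \rho^{1/2}\de].
$$
Since $\psi_{\fc'}=\psi_{\fc_\nu}^{\eta^0,L_1,\de_1}$, this is a strict chart at $y_\nu$. The bounds on $\de'$ give
$$
c(\rho^3\de')^\gamma\le s'\le c\,\de'^{\,\gamma},\qquad\la s'\de'\ge\rho^6\la^\ve\ge1 .
$$
So $(Q_\nu,\fc')$ is admissible, and $\de'\le\rho^{(j+1)/2}\de_0$. By H\"older's inequality and $p-1\le3$,
$$
\int_{Q_\nu}|T_\la F_\Delta|^p\lesssim\rho^{-3/(M-2)}\,\cN_{j+1}\,\la^{-3}s'\,\|F_\Delta\|_p^p .
$$
Insert this into \eqref{bn} and sum over $\Delta$ by \eqref{overlap}. Then sum over $\nu$ by \eqref{split} and \eqref{loc1}. This proves \eqref{rec}.

\subsection{Completing the proof}
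We have $3/(M-2)\le\ve/2$. For small $\rho$, the coefficient of $\cN_{j+1}$ in \eqref{rec} is thus at most $\rho^{-\ve}$. Moreover $\cN_J=0$ for some $J\le2\log\la/\log(1/\rho)+1$. Iterating \eqref{rec}, we find
$$
\cN_0\lesssim_{\rho,c}\la^{3\ve}\rho^{-\ve J}\lesssim_\rho\la^{5\ve}.
$$
Since $\ve$ is arbitrary, \eqref{start} gives \eqref{main}. \qed

\section{Proof of Proposition \ref{sharp}}\label{examples}

Both examples are modifications of known ones: the first of the Kakeya compression examples of \cite{Bo,Wi,BG}, the second of Bourgain's example \cite{Bo}. In both, $a\ge0$, $a=1$ near the origin, and $\supp a$ is so small that the order of contact on it is at most $k(0;0)$. By interpolation with the $L^\infty$ bound, we may assume that $p\ge2$. We let $r_0$ denote a small constant.

\subsection{The case $k=3$}
Put $F(t,r):=t(r^3-r^2/2)$ and
$$
\phi(x;\xi):=x'\cdot\xi+\tfrac12t\xi_1^2+F(t,\xi_2+t\xi_1).
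$$
Then $q_0(u)=\frac12(u_1^2-u_2^2)+u_2^3$. The null directions at $u=0$ are $(1,\pm1)$, and the cubic term vanishes on neither. So $\phi$ is hyperbolic near the origin, and $k(0;0)=3$. With $v(\xi):=(0,-\xi_1)$, a direct computation gives
\begin{equation}\label{compress}
\big(\nabla_\xi\phi(x;\xi)-v(\xi)\big)\cdot(1,-t)=x_1-tx_2 .
\end{equation}

Choose $\sim\la$ disjoint discs $\theta$ of radius $r_0\la^{-1/2}$, with centers $|\xi_\theta|\le r_0$. Put $f_\theta(\xi):=1_\theta(\xi)e^{-i\la v(\xi_\theta)\cdot\xi}$ and
$$
\mathcal T_\theta:=\{x:\ |t|\le r_0,\ |\nabla_\xi\phi(x;\xi_\theta)-v(\xi_\theta)|\le\la^{-1/2}\}.
$$
For $x\in\mathcal T_\theta$, the function $\la(\phi(x;\xi)-v(\xi_\theta)\cdot\xi)$ varies by $O(r_0)$ on $\theta$. Hence $|T_\la f_\theta|\gtrsim\la^{-1}$ on $\mathcal T_\theta$.

Each tube $\mathcal T_\theta$ has volume $\sim\la^{-1}$. By \eqref{compress}, all of them lie in a set of volume $O(\la^{-1/2})$ around the surface $x_1=tx_2$. By the inequalities of Khinchin and H\"older, there is a choice of signs such that $f:=\sum\pm f_\theta$ satisfies
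$$
\|T_\la f\|_p^p\gtrsim\la^{-p}\int\Big(\sum_\theta1_{\mathcal T_\theta}\Big)^{p/2}\gtrsim\la^{-p}\la^{\frac12(\frac p2-1)}.
$$
Since $\|f\|_\infty=1$, the estimate \eqref{main} with $\|f\|_\infty$ on the right requires $\frac{3p}4+\frac12\ge3$. This means $p\ge10/3$.

\subsection{General $k$}
Write $r:=\xi_2+t\xi_1$, and put
$$
\phi(x;\xi):=x'\cdot\xi+\tfrac12r^2+tr^3+t\xi_1^k .
$$
Then $q_0(u)=u_1u_2+u_2^3+u_1^k$. So $\phi$ is hyperbolic near the origin, and $k(0;0)=k$.

Let $h:=\la^{-1/k}$ and $f(\xi):=\chi(\xi/h)$, where $\chi\ge0$ is smooth, supported in the unit disc, and equal to $1$ for $|\xi|\le1/2$. In the variables $(\xi_1,r)$,
$$
\phi=\big[(x_1-tx_2)\xi_1+t\xi_1^k\big]+\big[x_2r+\tfrac12r^2+tr^3\big].
$$
Consider the points $x$ with
$$
|t|\le r_0,\qquad|x_2|\le r_0h,\qquad|x_1-tx_2|\le r_0(\la h)^{-1}.
$$
They form a set of measure $\sim\la^{-1}$. For such $x$, the first bracket is $O(r_0/\la)$ on $\supp f$. The second bracket does not depend on $\xi_1$, and it has a non-degenerate critical point at some $r=O(r_0h)$. Since $\la h^2\to\infty$, stationary phase in $r$ gives $|T_\la f(x)|\gtrsim h\la^{-1/2}$. Thus
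$$
\|T_\la f\|_p^p\gtrsim h^p\la^{-p/2-1},\qquad\|f\|_p^p\sim h^2 .
$$
So \eqref{main} requires $2-\frac p2\le\frac{p-2}k$. This means $p\ge4-\frac4{k+2}$. \qed

\end{document}
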